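# The three-dimensional uniform spanning tree is not mean-field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the growth exponent $\beta$ of loop-erased random walk on $\mathbb Z^3$ satisfies $3/2<\beta<5/3$. Consequently the uniform spanning tree on $\mathbb Z^3$ has volume growth exponent strictly less than $2$ and spectral dimension strictly less than $4/3$. Thus Alexander–Orbach behaviour fails in dimension three, the last dimension in which this was undecided.

## 1. Introduction

The loop erasure of a simple random walk on $\mathbb Z^3$, stopped at distance $n$, has expected length $n^{\beta+o(1)}$ [Sh]. Simulations give $\beta\approx1.624$ [Wi10]. Lawler [La99] proved $1<\beta\le 5/3$. The lower bound was improved to $1.0001$ by Liu [Liu] and then to $3/2$ by Cai [Cai]. The best previously known bounds are therefore
$$3/2\le\beta\le5/3 .$$

Both endpoints are distinguished values. The upper one is the Flory exponent. The lower one is where the uniform spanning tree $\mathcal U$ of $\mathbb Z^3$ would have mean-field intrinsic exponents. Indeed, by [ACHS], its intrinsic balls and heat kernel almost surely satisfy
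$$|B_{\mathcal U}(0,r)|=r^{3/\beta+o(1)},\qquad p^{\mathcal U}_{2n}(0,0)=n^{-3/(3+\beta)+o(1)}. \tag{1.1}$$
Shiraishi and Watanabe [SW] found log-logarithmic fluctuations around these powers. They pointed out [SW, Remark 1.5] that the powers themselves were not known to differ from the high-dimensional ones, $r^2$ and $n^{-2/3}$. They agree exactly when $\beta=3/2$, which Cai's bound allows.

**Theorem 1.** $\;3/2<\beta<5/3$.

**Corollary 2.**

1. The volume growth exponent $d_f=3/\beta$ and the spectral dimension $d_s=6/(3+\beta)$ of $\mathcal U$ satisfy $9/5<d_f<2$ and $9/7<d_s<4/3$.
2. There is $c>0$ such that, for all large $n$, two independent infinite loop-erased walks from $0$ have at least $cn^{2\beta-3}$ common points at distance between $n/4$ and $n$ from $0$, with probability at least $c$.

The trees of the uniform spanning forest of $\mathbb Z^d$ have $d_s=4/3$ for $d\ge4$ [Hut, HH], and $d_s=16/13$ for $d=2$ [BM]. So the Alexander–Orbach value $4/3$ holds if and only if $d\ge 4$. Our proof does not give explicit gaps in Theorem 1.

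**Input.** Put $\alpha=2-\beta\in[1/3,1)$. Let $S^1,S^2$ be independent walks from $0$, and let $T^i$ be their exit times from the Euclidean ball of radius $n$. Apart from standard facts, Theorem 1 uses only the estimate of Li and Shiraishi [LS, Corollary 1.3]:
$$\mathrm{Es}(n):=\mathbb P\big(\mathrm{LE}(S^1[0,T^1])\cap S^2[1,T^2]=\emptyset\big)\asymp n^{-\alpha}. \tag{1.2}$$

**Method.** Section 3 proves a variance inequality for the components of a wired spanning tree. It attaches a Hilbert space vector to each edge. Sections 4 and 5 show that three disjoint branches forget, over many scales, which started where. If $\beta\le3/2$, this forces the vectors to fluctuate by a fixed fraction of their size at every scale, which contradicts orthogonality of martingale increments (Section 6). Section 7 proves the upper bound.

Cai's proof uses log-concave polynomials, and Section 3 is in the same spirit. Its proof uses the determinantal stability method of [BB, MSS]. Section 4 follows Kesten's separation scheme [Ke]; two-arm versions appear in [Sh, La20]. Section 7 combines Lawler's third-moment bound [La99] with fluctuations at many scales, an idea used for Brownian exponents in [La98].

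## 2. Preliminaries

We write $|z|$ for the $\ell^\infty$ norm, $e_1,e_2,e_3$ for the coordinate vectors, and $\Lambda_r=\{z\in\mathbb Z^3:|z|\le r\}$. *Level $r$* is the set $\{|z|=r\}$. The Green function of the walk killed on leaving $U$ is $G_U$, and $G=G_{\mathbb Z^3}$. Constants $c,C$ are universal unless they carry a parameter as subscript.

We use standard Green function and hitting estimates and Harnack's inequality [LL, Chapters 4 and 6]. For $1\le\rho\le n/2$, the $\rho$-neighbourhood $E$ of an axis-parallel segment of length $n$ satisfies
$$\operatorname{cap}(E)\le Cn/\log(n/\rho), \tag{2.1}$$
because the sum of $G(\cdot,w)$ over the segment is at least $c\log(n/\rho)$ on $E$.

### Weights

A walk $\omega$ with $n$ steps has weight $p(\omega)=6^{-n}$. For a tuple of walks, weights multiply. A *path* is a self-avoiding walk. For finite $V$, let $F_U(V)$ be the exponential of the random walk loop measure of the loops in $U$ that meet $V$, and put $F=F_{\mathbb Z^3}$. We recall from [LL, Chapter 9] that $F_U(V)=\det(G_U|_{V\times V})$ for $V\subset U$, that
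$$F_U(V\cup V')=F_U(V)F_{U\setminus V}(V')\le F_U(V)F_U(V'), \tag{2.2}$$
and that the walks in $U$ with loop erasure $\omega$ have total weight $p(\omega)F_U(\omega)$.

For distinct $t,t'\notin U$, let $H_U(t,t')$ be the total weight of walks from $t$ to $t'$ with all other vertices in $U$. Given distinct points $t_1,\dots,t_k,t_1',\dots,t_k'\notin U$, let $\mathcal Z_U$ be the sum of $p(\omega)F_U(\bigcup_i\omega_i)$ over disjoint paths $\omega_i$ from $t_i$ to $t_i'$ with interiors in $U$. For any disjoint $U_1,\dots,U_k\subset U$,
$$\prod_i H_{U_i}(t_i,t_i')\le \mathcal Z_U\le\prod_iH_U(t_i,t_i'). \tag{2.3}$$
The upper bound follows from (2.2). For the lower bound, keep only paths and loops inside the sets $U_i$.

**Lemma 2.1.** For $r'\ge2r\ge2$, the loops meeting both $\Lambda_r$ and $\mathbb Z^3\setminus\Lambda_{r'}$ have measure at most $Cr/r'$.

*Proof.* For $x,y\in\Lambda_r$, let $Q(x,y)$ be the probability that the walk from $x$, after leaving $\Lambda_{r'}$, first re-enters $\Lambda_r$ at $y$. On $\Lambda_r$ we have $G=G_{\Lambda_{r'}}+QG$. So the measure in question is $-\log\det(I-Q)=\sum_n \operatorname{tr}(Q^n)/n$. The row sums of $Q$ are at most $\min(1-c,Cr/r')$, and Harnack's inequality gives $Q(x,y)\le CQ(0,y)$. Hence $\operatorname{tr}Q^n\le C(r/r')(1-c)^{n-1}$. ∎

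The next lemma is a version of [Ma, Proposition 3.5].

**Lemma 2.2.** Suppose $0\in O$ and $O\cap\Lambda_n\subset\{z_1\le0\}$. For the walk $S$ from $0$, let $\tau$ be the hitting time of level $n$ and $\sigma$ the first return time to $O$. Then
$$\mathbb P(\tau<\sigma,\ S_\tau\cdot e_1=n)\ge\tfrac16\,\mathbb P(\tau<\sigma).$$

*Proof.* Let $f(z)=\mathbb P_z(S_\tau\cdot e_1=n)$, so $f(0)=1/6$. We claim that $f\le1/6$ on $\Lambda_n\cap\{z_1\le0\}$. In continuous time the coordinates are independent. Moving $z_2$ and $z_3$ to $0$ stochastically increases their exit times from $(-n,n)$, and so increases $f$. Increasing $z_1$ increases $f$ by the translation coupling. This proves the claim. Optional stopping now gives
$$\tfrac16\le\mathbb P(\tau<\sigma,\ S_\tau\cdot e_1=n)+\tfrac16\mathbb P(\sigma\le\tau).\qquad∎$$

### The wired tree

For finite $D\subset\mathbb Z^3$, identify all vertices outside $D$, take a uniform spanning tree, and delete the identified vertex. Let $\Pi$ be the resulting partition of $D$ into components, and write $a\sim b$ if $a$ and $b$ lie in the same component. Put
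$$Z_D(A)=\mathbb P(\text{the points of }A\text{ lie in distinct components}),\qquad u_D(a,b)=\mathbb P(a\not\sim b).$$
Let $\gamma_a$ be the tree path from $a$, including the step that leaves $D$. By Wilson's algorithm [Wi96], $(\gamma_a)_{a\in A}$ equals a given tuple $\gamma$ of such paths, disjoint in $D$, with probability
$$p(\gamma)F_D\Big(\bigcup_a\gamma_a\Big). \tag{2.4}$$
The sum of these probabilities is $Z_D(A)$.

## 3. A variance inequality

For a real symmetric matrix $X$ indexed by $D$, define a matrix indexed by the components:
$$X_\Pi(V,V')=\sum_{a\in V,\,b\in V'}X(a,b).$$

**Theorem 3.1.** $\operatorname{Var}(\operatorname{tr}X_\Pi)\le\mathbb E\operatorname{tr}(X_\Pi^2)$.

*Proof.* Give each edge leaving $D$ its own outer endpoint, and let $\partial$ be the set of these endpoints. Wired spanning trees correspond to acyclic maps $f:D\to D\cup\partial$ that send each vertex to a neighbour.

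Work in $\mathbb R^{D\cup\partial}$ with basis $(\mathbf 1_v)$. Extend $X$ by zero, let $J$ be the coordinate projection onto $\partial$, and set
$$L_v=\sum_{w\text{ adjacent to }v}(\mathbf 1_v-\mathbf 1_w)(\mathbf 1_v-\mathbf 1_w)^{\mathsf T},\qquad \Phi(z,t)=\det\Big(\sum_{v\in D}z_vL_v+tJ+X\Big).$$
If all variables lie in the open upper half-plane, the matrix has positive definite imaginary part, so $\Phi\neq0$. That is, $\Phi$ is *stable*. By the Gauss–Lucas and Hurwitz theorems, differentiating in a variable or setting it to zero gives a stable polynomial or zero. So the coefficient $\psi(t)$ of $\prod_vz_v$ in $\Phi$ is stable or zero.

A determinant is affine in the coefficient of each rank-one summand. Hence $\psi$ is the sum, over all maps $f$ to neighbours, of the coefficient of $\prod_v z_v$ in
$$\det\Big(\sum_v z_vn_vn_v^{\mathsf T}+tJ+X\Big),\qquad n_v=\mathbf 1_v-\mathbf 1_{f(v)}.$$
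If $f$ has a cycle, the $n_v$ are linearly dependent and this coefficient vanishes.

If $f$ is acyclic, the $n_v$ and the $\mathbf 1_b$, $b\in\partial$, form a basis of determinant $\pm1$. The dual vector to $\mathbf 1_b$ is the indicator of the tree rooted at $b$. Let $P$ be the matrix with these indicators as columns. Changing basis shows that the coefficient is
$$\det\big(P^{\mathsf T}(tJ+X)P\big)=\det(tI+P^{\mathsf T}XP).$$
Here $P^{\mathsf T}XP$ is $X_\Pi$ padded with zeros.

So the real monic polynomial $\mathbb E\det(tI+P^{\mathsf T}XP)$ is stable, and therefore has only real roots. The sum of the squares of its roots is
$$(\mathbb E\operatorname{tr}X_\Pi)^2-\mathbb E\big[(\operatorname{tr}X_\Pi)^2-\operatorname{tr}(X_\Pi^2)\big],$$
and this is nonnegative. ∎

Define
$$\ell(X)=\mathbb E\operatorname{tr}X_\Pi,\qquad B(X,Y)=\mathbb E\big[\operatorname{tr}X_\Pi\operatorname{tr}Y_\Pi-\operatorname{tr}(X_\Pi Y_\Pi)\big].$$
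Theorem 3.1 says that the form $\ell(X)\ell(Y)-B(X,Y)$ is positive semidefinite. Hence $\|X\|^2:=2\ell(X)^2-B(X,X)$ defines a Hilbert seminorm, and Cauchy–Schwarz gives
$$|B(X,Y)|\le\|X\|\,\|Y\|. \tag{3.1}$$

Let $\Delta_{ab}=(\mathbf 1_a-\mathbf 1_b)(\mathbf 1_a-\mathbf 1_b)^{\mathsf T}$. The matrix $(\Delta_{ab})_\Pi$ has rank at most one, so $B(\Delta_{ab},\Delta_{ab})=0$ and
$$\|\Delta_{ab}\|=2\sqrt2\,u_D(a,b). \tag{3.2}$$
Computing a $2\times2$ Gram determinant gives
$$B(\Delta_{xx'},\Delta_{ab})=\mathbb E\big[\mathbf 1_{\{x\not\sim x'\}}\,\varphi(a,b)\big], \tag{3.3}$$
where $\varphi$ is defined as follows. Merge the components of $x$ and $x'$ into one class, and leave the other components as classes. Then

- $\varphi(a,b)=0$ if $a,b$ are in the same class;
- $\varphi(a,b)=3$ if exactly one of them is in the merged class;
- $\varphi(a,b)=4$ otherwise.

Note that $\varphi$ is a pseudometric. From (3.1)–(3.3), for distinct $x,a,b$,
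$$3Z_D(\{x,a,b\})=B(\Delta_{xa},\Delta_{xb})\le8\,u_D(x,a)\,u_D(x,b). \tag{3.4}$$

## 4. Arm estimates

From now on $r,r'$ are powers of $2$. Call $D$ an *$R$-domain* if $\Lambda_R\subset D\subset\Lambda_{3R}$. We always take $R$ large, and write $r_*$ for the power of $2$ in $(R/4,R/2]$.

### 4.1 Connecting separated points

Let $0<\delta\le1/10$. Points at level $r$ are *$\delta$-separated* if they are at distance at least $\delta r$ from each other and from the twelve edges of the cube $\Lambda_r$. Let $Q(t)$ be the cube of radius $\lfloor\delta|t|/10\rfloor$ centred at $t$. For $t\in O$, let $\operatorname{esc}_O(t)$ be the probability that the walk from $t$ reaches the boundary of $Q(t)$ strictly before returning to $O$.

**Lemma 4.1.** There is $C_0$, independent of $\delta$, with the following property. Let $\delta r\ge100$, $r'\ge8r$ and $k\le3$. Let $t_1,\dots,t_k$ be $\delta$-separated at level $r$, and $t'_1,\dots,t'_k$ be $\delta$-separated at level $r'$. Let $O$ contain these points and avoid the shell $\{r<|z|<r'\}$. Then there are disjoint sets $U_i\subset\{r/2<|z|<2r'\}\setminus O$ with
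$$c_\delta\Big(\frac r{r'}\Big)^{C_0}\frac{\operatorname{esc}_O(t_i)\operatorname{esc}_O(t_i')}{r'}\le H_{U_i}(t_i,t_i')\le H_{\mathbb Z^3\setminus O}(t_i,t_i')\le C\,\frac{\operatorname{esc}_O(t_i)\operatorname{esc}_O(t_i')}{r'}.$$
The same holds if $t_k$ is instead a point $y=\pm se_1$ with $3r/2\le s\le r'/4$, and $y$ is the only point of $O$ in the shell.

*Proof.* Split a walk at its first visit to the boundary of $Q(t_i)$ and its last visit to the boundary of $Q(t_i')$. The middle parts have total weight at most $C/r'$. This gives the upper bound.

Each of the cubes meets $O$ only in a half-space bounded by a plane through its centre. Call the face pointing into the shell its *free face*; for $y$, use the outward face. By Lemma 2.2, requiring the first and last parts of the walk to use the free faces costs a factor of at most $36$.

Join the free faces of $Q(t_i)$ and $Q(t_i')$ by a tube $V_i$ in the shell, containing a neighbourhood of both faces. We take the tubes disjoint from each other, from $O$ and from the other cubes, as follows.

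Between levels $5r/4$ and $r'/2$, they follow distinct coordinate half-axes and have radius $|z|/100$ near $z$. The tube from $y$ starts at $Q(y)$ and follows the half-axis containing $y$. In the two end regions, join the faces to the required half-axes by disjoint polygonal arcs. This is possible for any pairing, since arcs do not disconnect a three-dimensional region. By compactness of the set of rescaled $\delta$-separated positions, these arcs can be given relative width $c_\delta$ and relative length at most $C_\delta$.

Each tube is then a Harnack chain of at most $C_\delta+C\log(r'/r)$ balls. So $G_{V_i}\ge c_\delta(r/r')^{C_0}/r'$ between the two free faces. Take $U_i=(Q(t_i)\cup V_i\cup Q(t_i'))\setminus O$. ∎

### 4.2 Factorization

A *source set* is one of the following:

- $\{0,e\}$, where $e$ is a neighbour of $0$;
- a set of three neighbours of $0$;
- $\{0,e_2,y\}$, where $y=\pm se_1$ and $s=3\cdot2^j$ for some $j\ge0$.

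Let $A$ be a source set and $k=|A|$. An *inner configuration* $\eta$ at level $r$ consists of disjoint paths, one from each point of $A\cap\Lambda_r$, stopped on first reaching level $r$. An *outer configuration* $\zeta$ at level $r\le r_*$ is an ordered $k$-tuple of paths, disjoint in $D$, that start at level $r$, never return to it, and stop on leaving $D$. In both cases the endpoints at level $r$ are called *tips*.

Let $h_\eta(t)$ be the probability that the walk from $t$ never returns to $\eta$. Let $g_\zeta(t)$ be the probability that the walk from $0$ hits $\zeta$ before leaving $D$, and does so first at $t$. Define
$$W(\eta)=p(\eta)F(\eta)\prod_{\text{tips }t}h_\eta(t),\qquad W'(\zeta)=p(\zeta)F_D(\zeta)\prod_{\text{tips }t}g_\zeta(t).$$
Let $M_r=M_r(A)$ and $N_r=N_r^{(k)}$ be the sums of these weights at level $r$. Let $M_r^\delta$ and $N_r^\delta$ be the sums over configurations with $\delta$-separated tips. Note that $M_r$ does not depend on $D$, and $N_r$ depends on $A$ only through $k$.

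For a single path, $W$ is the law of an initial segment of infinite loop-erased walk. Likewise $W'$ is the law of a segment of the loop erasure of the reversed walk from $0$ to the exterior of $D$. So (2.2) gives $M_r,N_r\le1$.

**Lemma 4.2.** Put $\epsilon(\delta)=C/\log(1/\delta)$ for a suitable $C$. If $\delta r\ge1$, then
$$M_r-M_r^\delta\le\epsilon(\delta)M_{r/2},\qquad N_r-N_r^\delta\le\epsilon(\delta)N_{2r},$$
where the second inequality requires $2r\le r_*$.

*Proof.* Fix $\eta$ at level $r/2$. From each tip $t$, run an independent walk conditioned never to return to $\eta$. Erase its loops and stop the result at level $r$. This gives a path $\omega$ ending at $\tilde t$ with probability
$$p(\omega)F_{\mathbb Z^3\setminus\eta}(\omega)\,h_{\eta\cup\omega}(\tilde t)/h_\eta(t).$$
If $A$ contains a point $y$ with $|y|=3r/4$, do the same from $y$; its normalizing factor is at most $1$. By (2.2) and monotonicity of $h$, the weight of any extension of $\eta$ to level $r$ is at most $W(\eta)$ times its probability under this product law.

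Condition on all new tips but one. Let $E$ be the set of points at level $r$ within $\delta r$ of these tips or of an edge of $\Lambda_r$. By (2.1), a free walk from level $3r/4$ hits $E$ with probability at most $C/\log(1/\delta)$. From that level it avoids $\eta$ with probability at least $c$. So the same bound, with another $C$, holds for the conditioned walk. A union bound and summation over $\eta$ give the first inequality.

For the second, fix $\zeta$ at level $2r$. From each tip $t$, use walks to $0$ in $D\setminus\zeta$, normalized by their total weight $g_\zeta(t)$. (If this is zero, all extensions have weight zero.) Erase loops and stop at level $r$. The same domination by the product law holds. Since $G_{D\setminus\zeta}(z,0)\asymp1/r$ for $r\le|z|\le3r/2$, such a walk hits $E$ with probability at most $C$ times the largest probability for a free walk from level $3r/2$. Apply (2.1) again. ∎

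**Proposition 4.3.** There is $r_0$ such that the following hold for every $R$-domain $D$.

(a) $N_{r_*}\ge c$.

(b) Suppose $r_0\le r\le r_*/8$ and $A\subset\Lambda_{r-1}$. The probability that the paths $(\gamma_a)_{a\in A}$ are disjoint, begin with $\eta$ at level $r$, and end with $\zeta$ at level $8r$ is at most $CW(\eta)W'(\zeta)$. Thus $Z_D(A)\le CM_rN_{8r}$. Here $A$ may be any set of at most three points.

(c) If $r\ge r_0$, $8r\le r'\le r_*$, and $A\subset\Lambda_{r'/4}$ is a source set, then $M_rN_{r'}\le C(r'/r)^{3C_0}Z_D(A)$.

*Proof.* (a) Put $r=r_*$, $o_i=(r/2)e_i$ and
$$U_i=D\cap\{z: z_i>r/4,\ |z_j|\le r/10\text{ for }j\ne i\}.$$
Keep only configurations with $\zeta_i\cap D\subset U_i$. Their tips are $1/10$-separated, and $F_D(\zeta)\ge\prod_i F_{U_i}(\zeta_i)$. By Harnack's inequality, $g_\zeta(t_i)$ is at least $c$ times the probability that a walk from $o_i$, killed outside $U_i$, first hits $\zeta_i$ at $t_i$.

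The resulting sum factorizes. Its $i$th factor is the probability that a walk from $o_i$ stays in $U_i$ until it leaves $D$, which is at least $c$. So $N_{r_*}^\delta\ge c$ for all $\delta\le1/10$.

(b) Lemma 2.1 gives
$$F_D(\eta\cup\zeta)\asymp F(\eta)F_D(\zeta). \tag{4.1}$$
A walk from a tip $t$ of $\eta$ reaches level $2r$ before returning to $\eta$ with probability at most $Ch_\eta(t)$. From there it first hits $\zeta$ at the tip $t'$, before leaving $D$, with probability at most $Cg_\zeta(t')$, by Harnack's inequality. Now use (2.2)–(2.4).

(c) Join $\delta$-separated configurations at levels $r$ and $r'$ using Lemma 4.1, with $O=\eta\cup\zeta\cup A$. We have $h_\eta(t)\le\operatorname{esc}_O(t)$ and, by reversal, $g_\zeta(t')\le C\operatorname{esc}_O(t')/r'$. If $y\in A$ lies outside $\Lambda_r$, then $\operatorname{esc}_O(y)\ge c$ by transience. The joined paths determine $\eta$ and $\zeta$. So (2.3), (2.4) and (4.1) give, for $\delta r\ge100$,
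$$Z_D(A)\ge c_\delta(r/r')^{3C_0}M_r^\delta N_{r'}^\delta. \tag{4.2}$$

Fix $\delta$ such that $\epsilon:=\epsilon(\delta)\le2^{-3C_0-1}$, and fix a power of two $r_0\ge100/\delta$. Straight paths along distinct half-axes show that $M_{r_0}^\delta\ge c\ge cM_{r_0}$. The proof of (a) gives $N_{r_*}^\delta\ge cN_{r_*}$. Iterating Lemma 4.2 therefore yields
$$M_r\le C\sum_{i\ge0:\,2^{-i}r\ge r_0}\epsilon^iM^\delta_{2^{-i}r},\qquad N_{r'}\le C\sum_{j\ge0:\,2^jr'\le r_*}\epsilon^jN^\delta_{2^jr'}.$$
Multiply these inequalities and apply (4.2) to each term. The double series converges by the choice of $\epsilon$. ∎

In particular, for source sets $A\subset\Lambda_1$ and $r_0\le r\le r_*/8$,
$$Z_D(A)\asymp M_r(A)N_{8r}\asymp M_{r_*/8}(A). \tag{4.3}$$

### 4.3 Two and three arms

**Lemma 4.4.** For every $R$-domain $D$, every neighbour $e$ of $0$, and $r_0\le r\le r_*/8$,
$$M_r(\{0,e\})\asymp r^{-\alpha},\qquad u_D(0,e)\asymp R^{-\alpha},\qquad N^{(2)}_{8r}\asymp(r/R)^\alpha .$$
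Moreover, $u_D(0,b)\le C(|b|/R)^\alpha$ for all $b\in D$.

*Proof.* The Euclidean ball of radius $32r$ is a $16r$-domain. In it, $u(0,e)$ differs from $\mathrm{Es}(32r)$ by at most the probability that two independent walks have the same exit point. That probability is $O(r^{-2})$. So (1.2) and (4.3) give the first estimate, and (4.3) then gives the next two.

For the last, take the least $r\ge r_0$ with $r>|b|$, and use Proposition 4.3(b) with $M_r\le1$. If this $r$ exceeds $r_*/8$, the bound is trivial. ∎

**Lemma 4.5.** Let $D$ be an $R$-domain and $y=\pm se_1$, where $s=3\cdot2^j$ and $2r_0\le s\le R/100$. Then
$$Z_D(\{0,e_2,y\})\ge cs^\alpha/R .$$

*Proof.* We first count branch points to show that, for $r\ge r_0$,
$$\max_A M_r(A)\ge c/r, \tag{4.4}$$
where $A$ ranges over triples of neighbours of $0$.

Take $a=0$ and $b=L_1re_1$, and consider the wired tree of $\Lambda_{2L_2r}$. Choose the constant $L_1$ so that a walk from either point comes within $4r$ of the other with probability at most $1/8$. By Lemma 4.4, choose the constant $L_2>L_1$ so that $u_{\Lambda_{L_2r}}(a,b)\le1/4$.

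On the edges inside the smaller cube, the wired tree of the larger cube stochastically dominates that of the smaller one [BLPS, Sections 4–5]. Hence, with probability at least $1/2$, the paths $\gamma_a$ and $\gamma_b$ merge at a point $z\in\Lambda_{L_2r}$ at distance more than $4r$ from $a$ and $b$.

Fix such a $z$. By Wilson's algorithm, $\gamma_a\cup\gamma_b$ equals a given tripod centred at $z$ with probability $p\cdot F_{\Lambda_{2L_2r}}$ of that tripod. Deleting $z$ changes this weight by a bounded factor, and leaves three disjoint paths from neighbours of $z$. Cut them on first reaching distance $r$ from $z$, obtaining a translate of an inner configuration $\eta$.

By (2.2), the continuations to $a$ and $b$ each have total weight at most $Ch_\eta(t)/r$, where $t$ is the relevant tip. The continuation to the boundary has weight at most $Ch_\eta(t)$. So the probability of merging at $z$ is at most $Cr^{-2}\max_AM_r(A)$. There are $O(r^3)$ choices of $z$, which proves (4.4).

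Choose $A$ attaining the maximum in (4.4) at level $r_*/8$. By (4.3), $Z_D(A)\ge c/R$. By (4.3), (3.4), the triangle inequality for $u$, and Lemma 4.4,
$$M_r(A)\le CZ_{\Lambda_{16r}}(A)\le Cr^{-2\alpha}.$$
Using (4.3) once more gives $N^{(3)}_{8r}\ge cr^{2\alpha}/R$. Finally take $r=2s/3$. Proposition 4.3(c) gives
$$Z_D(\{0,e_2,y\})\ge cM_r(\{0,e_2\})N_{8r}^{(3)}\ge cr^\alpha/R.\qquad∎$$

## 5. Three arms forget their starting points

Let $A=\{0,e_2,y\}$ be a source set with $|y|=s$. Let $\mathbb P^*$ be the law of the wired tree of $D$ conditioned on the points of $A$ lying in distinct components.

**Proposition 5.1.** For every $\varepsilon>0$ there are integers $L\ge100$ and $s_0$ with the following property. If $s\ge s_0$, $D$ is an $R$-domain with $R\ge Ls$, and $w\in D$ has $|w|\ge Ls$, then
$$|\mathbb P^*(w\sim a)-\mathbb P^*(w\sim b)|\le\varepsilon\qquad\text{for all }a,b\in A.$$

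*Proof.* We choose parameters in the order $\delta,K,n,\lambda,L,s_0$. Here $K\ge32$ and $\lambda\ge2K^2$ are powers of $2$. Put $r_j=(8s/3)\lambda^{j-1}$ for $1\le j\le n$. Taking $L$ and $s_0$ large makes all the estimates of Section 4 available at these levels.

**Step 1: most scales are good.** At scale $j$, cut each of the three paths at its first visit to level $r_j$ and its last visit to level $8r_j$. This gives an inner configuration, an outer configuration, and three *connectors*. Call $j$ *good* if both configurations have $\delta$-separated tips and the connectors lie in
$$S_j=\{r_j/K<|z|<Kr_j\}.$$

Write $r=r_j$. By Lemma 4.2 and Proposition 4.3, separation fails with $\mathbb P^*$-probability at most
$$C\epsilon(\delta)\,\frac{M_{r/2}N_{8r}+M_rN_{16r}}{Z_D(A)}\le C\epsilon(\delta).$$

Now condition on separated configurations with union $O$, and put
$$m=r^{-3}\prod_{\text{six tips }t}\operatorname{esc}_O(t).$$
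By (2.3) and Lemma 4.1, the total weight of the connectors is at least $c_\delta m$. Walks from a given point of $Q(t_i)$ to a given point of $Q(t_i')$ that leave $S_j$ have total weight at most $C/(Kr)$. So the triples in which some connector leaves $S_j$ have weight at most $Cm/K$.

Let $\mathcal J$ be the set of good scales. Markov's inequality gives
$$\mathbb P^*(|\mathcal J|<n/2)\le C\epsilon(\delta)+C_\delta/K. \tag{5.1}$$

**Step 2: resampling.** Erase the interiors of the connectors at all good scales. Condition on $\mathcal J$ and on the unordered collection of remaining pieces, and let $O$ be their union.

For $j\in\mathcal J$, let $\Omega_j$ be the set of triples of disjoint paths with interiors in $S_j\setminus O$ that join the three inner tips to the three outer tips, *in any order*. The path triples compatible with the conditioning correspond exactly to $\prod_{j\in\mathcal J}\Omega_j$. Indeed, the shells $S_j$ are disjoint. Replacing connectors inside one shell therefore changes neither the cutting points nor the goodness of any scale.

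By (2.4) and (2.2), the conditional law of $(\omega^j)_{j\in\mathcal J}$ is proportional to
$$\prod_jp(\omega^j)\cdot F_{D\setminus O}\Big(\bigcup_j\omega^j\Big).$$
A loop meeting $q$ of the shells crosses at least $q-1$ of the gaps between consecutive shells. By Lemma 2.1,
$$0\le\sum_j\log F_{D\setminus O}(\omega^j)-\log F_{D\setminus O}\Big(\bigcup_j\omega^j\Big)\le CnK^2/\lambda.$$
So the conditional law is within $CnK^2/\lambda$ in total variation of the product law with weights $p(\omega^j)F_{D\setminus O}(\omega^j)$.

Under the product law, (2.3) and Lemma 4.1 show that each of the six pairings at a good scale has probability at least some $\kappa=\kappa(\delta)>0$. The law of each pairing is thus a mixture that gives weight $6\kappa$ to the uniform law. If one of several independent bijections is uniform, so is their composition.

Consequently, on $\{|\mathcal J|\ge n/2\}$, the conditional law of the bijection from $A$ to the three final pieces is within
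$$(1-6\kappa)^{n/2}+CnK^2/\lambda \tag{5.2}$$
of uniform in total variation.

**Step 3: attaching $w$.** By Wilson's algorithm, $w\sim a$ exactly when an independent walk from $w$, killed on leaving $D$, hits $\gamma_a$ first among the three paths. This walk enters $\Lambda_{Kr_n}$ with probability at most
$$CK\lambda^n/L. \tag{5.3}$$
If it does not enter, it can only hit one of the three final pieces, and which one it hits does not depend on the erased connectors.

So the difference in the statement is at most a constant times the sum of (5.1), (5.2) and (5.3). Choosing the parameters in the stated order makes this less than $\varepsilon$. ∎

## 6. Proof that $\beta>3/2$

Suppose that $\alpha\ge1/2$. Let $R$ be a large power of $2$ and $D=\Lambda_{2R}$. For each $x\in\Lambda_R$, the translate $D-x$ is an $R$-domain, so Sections 4 and 5 apply with centre $x$.

Put $U_x=\Delta_{x,x+e_2}$. By (3.2) and Lemma 4.4, for $x\in\Lambda_R$ and $b\in D$,
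$$\|\Delta_{xb}\|\le C(|x-b|/R)^{1/2},\qquad \|U_x\|\le CR^{-1/2}. \tag{6.1}$$

Fix $L,s_0$ from Proposition 5.1 with $\varepsilon=1/8$. Let $s=3\cdot2^j$ satisfy $\max(s_0,2r_0)\le s\le R/(2L)$. For $x\in Q_0:=[0,R/2)^3\cap\mathbb Z^3$, put
$$x'=x+e_2,\qquad y=x+se_1,\qquad w=x+Lse_3,\qquad Y_x=\Delta_{yw}-\Delta_{xw}.$$

**Step 1: $Y_x$ distinguishes $U_x$ from $U_y$.** We evaluate $B(U_x,Y_x)$ by (3.3). On $\{x\not\sim x'\}$, the difference $\varphi(y,w)-\varphi(x,w)$ vanishes unless $y$ lies in a third component. In that case it equals $3$ if $w\sim x$ or $w\sim x'$, equals $-3$ if $w\sim y$, and equals $1$ otherwise.

Let $\pi_a$ be the probability that $w\sim a$, given that $x,x',y$ lie in distinct components. Then
$$B(U_x,Y_x)=Z_D(\{x,x',y\})\,\big[1+2(\pi_x-\pi_y)+2(\pi_{x'}-\pi_y)\big].$$
The bracket is at least $1/2$ by Proposition 5.1. Exchanging the roles of $x$ and $y$ shows likewise that $B(U_y,Y_x)\le0$. Lemma 4.5 now gives
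$$B(U_x-U_{x+se_1},Y_x)\ge c_1s^{1/2}/R. \tag{6.2}$$

**Step 2: averaging over a small cube.** Since $\varphi$ is a pseudometric,
$$|B(U_z,\Delta_{ab}-\Delta_{a'b'})|\le B(U_z,\Delta_{aa'})+B(U_z,\Delta_{bb'}).$$
By (3.1) and (6.1), for $x,\tilde x\in Q_0$ and $z\in\Lambda_R$,
$$|B(U_z,Y_x-Y_{\tilde x})|\le C|x-\tilde x|^{1/2}/R.$$
Fix an integer $m$ so large that the right side is at most $c_1s^{1/2}/(4R)$ whenever $|x-\tilde x|\le2^{j-m}$. This $m$ does not depend on $j$ or $R$. Assume from now on that $j\ge m$.

Let $q\subset Q_0$ be a dyadic cube of side $2^{j-m}$, and let $\bar U_q$ be the average of $U_x$ over $x\in q$. Fix $\tilde x\in q$. Replacing $Y_x$ by $Y_{\tilde x}$ in (6.2) and averaging gives
$$B(\bar U_q-\bar U_{q+se_1},Y_{\tilde x})\ge c_1s^{1/2}/(2R).$$
By (6.1), $\|Y_{\tilde x}\|\le C(Ls/R)^{1/2}$. So (3.1) yields
$$\|\bar U_q-\bar U_{q+se_1}\|^2\ge c_2/R, \tag{6.3}$$
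where $c_2>0$ does not depend on $j$, $q$ or $R$.

**Step 3: orthogonality.** Choose a uniform point of $Q_0$, and write $\mathbf E$ for the expectation over this choice. Let $V_i$ be the average of $U$ over the dyadic cube of side $2^i$ containing the point. Then $(V_i)$ is a reverse martingale, so its increments are orthogonal for the seminorm $\|\cdot\|$.

In a dyadic cube of side $2^{j+2}$, translation by $se_1$ maps the first quarter, in the $e_1$ direction, onto the last quarter. Hence (6.3) gives
$$\mathbf E\|V_{j-m}-V_{j+2}\|^2\ge c_2/(8R).$$
For large $R$ there are at least $c\log R$ admissible values of $j$ for which the intervals $[j-m,j+2]$ are disjoint. Summing over them and using (6.1),
$$\frac{c\log R}{R}\le\mathbf E\|V_0\|^2\le\frac CR .$$
This is false for large $R$. Therefore $\alpha<1/2$, that is, $\beta>3/2$. ∎

## 7. Proof that $\beta<5/3$

Let $\xi_x$ be the conditional probability, given $\gamma_x$, that an independent walk from $x$ leaves $D$ without returning to $\gamma_x\cap D$. By Lemma 4.4, $\mathbb E\xi_0\asymp R^{-\alpha}$ in every $R$-domain. We first prove a form of Lawler's third-moment bound.

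**Lemma 7.1.** If $D=\Lambda_{2R}$, then $\mathbb E\xi_x^3\le C/R$ for some $x\in\Lambda_R$.

*Proof.* An *excursion* is a walk whose endpoints are outside $D$ and whose other vertices are in $D$. When erasing loops we treat its endpoints as distinct. The total weight of excursions meeting $\Lambda_R$ is
$$\mathcal C=\sum_{z\in\Lambda_R}\mathbb P_z(\text{leave }D\text{ before returning to }\Lambda_R)\le CR.$$
The bound follows from the last-exit decomposition and $G_D(0,z)\ge c/R$ on $\Lambda_R$.

Consider a path $\eta$ that enters $D$ on its first step, stays in $D$, and ends in $\Lambda_R$. Let $\xi(\eta)$ be the probability that a walk from its endpoint leaves $D$ without returning to $\eta\cap D$. By reversal,
$$\sum_{x\in\Lambda_R}\mathbb E\xi_x^3=\sum_\eta\big[p(\eta)F_D(\eta)\xi(\eta)\big]\,\xi(\eta)^2 .$$
The bracket is the weight of excursions whose loop erasure begins with $\eta$. The factor $\xi(\eta)^2$ is the weight of excursions that visit the endpoint of $\eta$ exactly once and avoid the rest of $\eta\cap D$.

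For different initial segments $\eta$ of one path, these latter families are disjoint, so their weights sum to at most $\mathcal C$. The whole sum is therefore at most $\mathcal C^2\le CR^2$. Since $|\Lambda_R|\ge R^3$, the lemma follows. ∎

**Proposition 7.2.** For large $R$, every $R$-domain satisfies $\mathbb E\xi_0^2\ge cR^{-2\alpha}\log R$.

*Proof.* Write $\xi=\xi_0$. Let $\mathcal F_r$ be generated by $\gamma_0$ up to its first visit to level $r$. We show that the martingale $\mathbb E[\xi\mid\mathcal F_r]$ moves at every scale, because a path confined to a thin tube is unusually easy to avoid.

Take $A=\{0,e_2\}$. By Lemmas 4.2 and 4.4, we can fix a universal $\delta$ such that $M_r^\delta\ge M_r/2$ and $N_r^\delta\ge N_r/2$ for all large $r\le r_*/2$. We will choose a power of two $K\ge256$ and then $\theta\in(0,1)$. Take $r$ large in terms of these, with $16Kr\le r_*$. The constants $c,C$ in (7.1)–(7.3) do not depend on $K$ or $\theta$.

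Let $\omega$ be the piece of $\gamma_0$ that ends at the first visit to level $Kr$ and starts at the last preceding visit to level $8r$. Call its first and last points $v$ and $v'$. Let $T\in\mathcal F_{Kr}$ be the event that $\omega$ lies in the tube
$$\Theta=\{z:8r\le z_1\le Kr,\ |z_2|,|z_3|\le\theta r\}.$$
Define
$$\rho=\frac1r\sum_{\omega\subset\Theta}p(\omega)F(\omega)\operatorname{esc}_\omega(v)\operatorname{esc}_\omega(v'),$$
where the sum is over paths from level $8r$ to level $Kr$ with interior strictly between these levels.

**Step 1: the probability of $T$.** We claim that
$$\mathbb P(T\mid\mathcal F_r)\le C\rho. \tag{7.1}$$
Given the initial segment $\eta$ with tip $t$, a continuation has probability equal to its weight $pF_{D\setminus\eta}$ divided by a normalizing factor that is at least $h_\eta(t)$. Fix $\omega$ and apply (2.2). The piece $\omega$ contributes at most $p(\omega)F(\omega)$. The connectors from $t$ to $v$ contribute at most $Ch_\eta(t)\operatorname{esc}_\omega(v)/r$. The continuations from $v'$ contribute at most $\operatorname{esc}_\omega(v')$. This proves (7.1).

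The event $T$ occurs if the underlying walk meets $\{8r\le|z|\le Kr\}$ only inside $\Theta$. This has probability bounded below in terms of $K$ and $\theta$. So (7.1) implies $\rho\ge\rho_0(K,\theta)>0$.

**Step 2: the gain on $T$.** We claim that, if $\theta$ is small enough in terms of $K$,
$$\mathbb E[\xi\mathbf 1_T]\ge c\rho M_r^\delta N_{8Kr}^\delta\ge c\rho K^\alpha R^{-\alpha}. \tag{7.2}$$
The second inequality is Lemma 4.4. For the first, note that $\mathbb E[\xi\mathbf 1_T]\ge\frac16\mathbb P(T,\,0\not\sim e_2)$.

Choose $\omega\subset\Theta$ as above. Choose a $\delta$-separated inner configuration $\eta$ at level $r$, with tips $t_1,t_2$, where $t_1$ belongs to the path from $0$. Choose a $\delta$-separated outer configuration $\zeta$ at level $8Kr$, with tips $t_1',t_2'$. Put $O=\eta\cup\omega\cup\zeta$. By Lemma 2.1,
$$F_D(O)\ge cF(\eta)F(\omega)F_D(\zeta).$$

We join $t_1$ to $v$, then $v'$ to $t_1'$, and $t_2$ to $t_2'$, in three disjoint regions. Apply the construction of Lemma 4.1 between levels $r$ and $8r$, with outer points $v$ and $-8re_1$. Apply it again between levels $Kr$ and $8Kr$, with inner points $v'$ and $-Kre_1$. The first two connections then have weights at least
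$$c\operatorname{esc}_O(t_1)\operatorname{esc}_O(v)/r\qquad\text{and}\qquad c\operatorname{esc}_O(v')\operatorname{esc}_O(t_1')/(Kr).$$

For the third connection, use the two remaining tubes and their cubes, together with
$$\{8r\le|z|\le Kr\}\setminus\big(\Theta\cup Q(v)\cup Q(v')\big).$$
By Lemma 2.2 and Harnack's inequality at both ends, its weight is at least
$$c\operatorname{esc}_O(t_2)\operatorname{esc}_O(t_2')\;G_{V\setminus\Theta}\big(-16re_1,-\tfrac{Kr}4e_1\big),\qquad V=\{10r<|z|<Kr/2\}. \tag{7.3}$$
Between these two points, $G_V\ge c/(Kr)$. Removing $\Theta$ lowers this by at most $C\operatorname{cap}(\Theta)/r^2\le CK/(r\log(K/\theta))$, by (2.1). For small enough $\theta=\theta(K)$, the Green function in (7.3) is therefore still at least $c/(Kr)$.

Multiply the three bounds, and use $h_\eta\le\operatorname{esc}_O$ and $g_\zeta\le C\operatorname{esc}_O/(Kr)$ at the tips. The resulting pair of paths realizes $T$ and determines $\eta,\omega,\zeta$. Summing (2.4) over these choices proves (7.2).

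**Step 3: summing over scales.** By (7.1) and (7.2),
$$\mathbb E\Big[\big(\mathbb E[\xi\mid\mathcal F_{Kr}]-\mathbb E[\xi\mid\mathcal F_r]\big)\mathbf 1_T\Big]\ge(cK^\alpha-C)\rho R^{-\alpha}.$$
Fix $K$ so that $cK^\alpha-C\ge1$, and then fix $\theta$. The martingale increment then has second moment at least $\rho_0^2R^{-2\alpha}$. There are at least $c\log R$ admissible scales $r=K^j$, and their increments are orthogonal. ∎

Apply Proposition 7.2 to $\Lambda_{2R}-x$, with $x$ from Lemma 7.1. For large $R$,
$$cR^{-2\alpha}\log R\le\mathbb E\xi_x^2\le(\mathbb E\xi_x^3)^{2/3}\le CR^{-2/3}.$$
Hence $\alpha>1/3$, that is, $\beta<5/3$. This completes the proof of Theorem 1. ∎

## 8. Proof of Corollary 2

Part 1 follows from Theorem 1 and (1.1).

For part 2, let $\eta$ be an infinite loop-erased walk from $0$, stopped on leaving the Euclidean ball of radius $n$. Let $D_n=\{z:|z-\frac n2e_1|<n/1000\}$. We use [ACHS, Proposition 3.16], in the form stated in [Cai, Section 5.1]: for distinct $z,w\in D_n$,
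$$\mathbb P(z\in\eta)\ge cn^{\beta-3},\qquad\mathbb P(z,w\in\eta)\le Cn^{\beta-3}|z-w|^{\beta-3}.$$
Let $I$ be the number of common points in $D_n$ of two independent copies of $\eta$. Then $\mathbb EI\ge cn^{2\beta-3}$. Since $2\beta-6>-3$ by Theorem 1,
$$\mathbb EI^2\le\mathbb EI+Cn^{2\beta-3}\sum_{0<|z|\le n}|z|^{2\beta-6}\le C(\mathbb EI)^2 .$$
The Paley–Zygmund inequality finishes the proof. ∎

## References

- [ACHS] O. Angel, D. A. Croydon, S. Hernandez-Torres, D. Shiraishi, Scaling limits of the three-dimensional uniform spanning tree and associated random walk, *Ann. Probab.* 49 (2021).
- [BB] J. Borcea, P. Brändén, Applications of stable polynomials to mixed determinants: Johnson's conjectures, unimodality, and symmetrized Fischer products, *Duke Math. J.* 143 (2008).
- [BLPS] I. Benjamini, R. Lyons, Y. Peres, O. Schramm, Uniform spanning forests, *Ann. Probab.* 29 (2001).
- [BM] M. T. Barlow, R. Masson, Spectral dimension and random walks on the two dimensional uniform spanning tree, *Comm. Math. Phys.* 305 (2011).
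- [Cai] G. Cai, A quadratic ancestor inequality for spanning trees, arXiv:2610.22180.
- [HH] N. Halberstam, T. Hutchcroft, Logarithmic corrections to the Alexander–Orbach conjecture for the four-dimensional uniform spanning tree, *Comm. Math. Phys.* 405 (2024).
- [Hut] T. Hutchcroft, Universality of high-dimensional spanning forests and sandpiles, *Probab. Theory Related Fields* 176 (2020).
- [Ke] H. Kesten, Scaling relations for 2D-percolation, *Comm. Math. Phys.* 109 (1987).
- [La98] G. F. Lawler, Strict concavity of the intersection exponent for Brownian motion in two and three dimensions, *Math. Phys. Electron. J.* 4 (1998).
- [La99] G. F. Lawler, Loop-erased random walk, in *Perplexing Problems in Probability*, Birkhäuser, 1999.
- [La20] G. F. Lawler, The infinite two-sided loop-erased random walk, *Electron. J. Probab.* 25 (2020).
- [LL] G. F. Lawler, V. Limic, *Random Walk: A Modern Introduction*, Cambridge University Press, 2010.
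- [LS] X. Li, D. Shiraishi, One-point function estimates for loop-erased random walk in three dimensions, *Electron. J. Probab.* 24 (2019).
- [Liu] R. Liu, An explicit lower bound for the growth exponent of three-dimensional loop-erased random walk, arXiv:2609.18643.
- [Ma] R. Masson, The growth exponent for planar loop-erased random walk, *Electron. J. Probab.* 14 (2009).
- [MSS] A. W. Marcus, D. A. Spielman, N. Srivastava, Interlacing families II: Mixed characteristic polynomials and the Kadison–Singer problem, *Ann. of Math.* 182 (2015).
- [Sh] D. Shiraishi, Growth exponent for loop-erased random walk in three dimensions, *Ann. Probab.* 46 (2018).
- [SW] D. Shiraishi, S. Watanabe, Volume and heat kernel fluctuations for the three-dimensional uniform spanning tree, arXiv:2211.15031.
- [Wi96] D. B. Wilson, Generating random spanning trees more quickly than the cover time, *Proc. 28th ACM STOC*, 1996.
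- [Wi10] D. B. Wilson, Dimension of the loop-erased random walk in three dimensions, *Phys. Rev. E* 82 (2010).
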